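\documentclass[12pt]{article}
\usepackage{fullpage, amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epf}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}

\title{\bf Conductors of general curves and rational points of the moduli space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for large $g$ there is a proper closed subset of the moduli space
$M_{g}$ outside of which, for every curve over every number field, the
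normalized logarithmic conductor is at most $O((\log g)^{-2})$ times the stable
Faltings height, up to a bounded term. No assumption is made on the reduction of
the curve. Consequently, the strong form of Lang's conjecture for the rational
points of $M_{g}$ follows from Szpiro's height conjecture with any constant
independent of the dimension. The inequality is unconditional, while the
application to Lang's conjecture is conditional.
\end{abstract}

\section{Introduction}

Harris, Mumford and Eisenbud proved in \cite{HM} and \cite{EH} that the coarse
moduli space $M_{g}$ of curves is of general type for $g\ge 24$. Lang's
conjecture \cite{L} then predicts a proper closed subset of $M_{g}$ containing
all but finitely many of the $K$-rational points, for every number field $K$.
See \cite{CHM} for this conjecture and its consequences for curves. The theorems
of Faltings \cite{F1}, \cite{F2} and the sparsity theorem of Ellenberg, Lawrence
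and Venkatesh \cite{ELV} do not reach this problem, because the primes of bad
reduction are not fixed and $M_{g}$ has no nonconstant map to an abelian
variety.

Elkies \cite{E} deduced Mordell's conjecture from the $abc$ conjecture, and one
can ask for a similar reduction for $M_{g}$. For a smooth projective
geometrically connected curve $X$ over $K$, let $h(X)$ be the stable Faltings
height of its Jacobian and let $N(X/K)$ be the norm of the conductor of the
Jacobian. The generalized Szpiro conjecture (see \cite{H}) predicts that
\begin{equation}\label{szpiro}
[K:\Q]\,h(X)\le \gamma \log N(X/K)+c(g, K).
\end{equation}
For $g=1$, every $\gamma>\frac{1}{2}$ is expected to be admissible. Over complex
function fields, the analogous inequality holds with $\gamma=\frac{1}{2}$ in
every dimension. It is the form of Arakelov's inequality which takes the local
monodromies into account (cf.\ \cite{JZ}). In the opposite direction, the
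height is known to bound the primes of bad reduction; see \cite{P}. But the
arithmetic Noether formula gives only the constant $\frac{1}{12}$ for semistable
curves, and this is compatible with (\ref{szpiro}).

We prove here that for a general curve the constant in the opposite inequality
tends to infinity with the genus. More precisely, outside a proper closed subset
of $M_{g}$ which is independent of $K$,
$$\frac{\log N(X/K)}{[K:\Q]}\le \frac{C}{(\log g)^{2}}\,h(X)+c(g),$$
where $C$ is an absolute constant (Theorem \ref{main}). Therefore Lang's
conjecture holds for $M_{g}$, $g$ large, as soon as (\ref{szpiro}) holds with
$\gamma<(\log g)^{2}/C$ (Corollary \ref{lang}). We do not prove Lang's
conjecture for $M_{g}$ unconditionally. We also stress that the value
$\gamma=\frac{g}{2}+\epsilon$, suggested by the coarser form of Arakelov's
inequality in \cite{D}, is not sufficient for our argument.

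The inequality comes from a modular form which is highly divisible at every bad
prime. At a prime of semistable reduction, it is enough that the form vanish to
high order on the boundary. The use of Weil-Petersson volumes to find such forms
is due to Bakker and Grushevsky \cite{BG}, following the dimension count of Tai
\cite{T}. We include a proof of the statement that we need and claim no novelty
for it. The main difficulty lies in the other primes. There the curve may even
have potentially good reduction, and the conductor records an automorphism of
the stable fiber. Thus the form must also vanish to high weighted order on every
twisted sector of the moduli stack. (For local contributions of this kind to
heights on stacks, see \cite{ESZ} and \cite{DY}.) We show that all twisted
sectors together impose a negligible proportion of linear conditions.

The plan of the paper is the following: In Section 2, we collect the facts on
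tautological classes and volumes that we use. In Section 3, we construct
sections vanishing along the boundary. In Section 4, we construct sections
vanishing on the twisted sectors. The main results are proved in Section 5.

\section{Tautological classes and volumes}

We fix our notation and recall some known results in this section.

The letter $C$ denotes positive absolute constants which may change from line to
line. We work over $\C$ unless another base is named. For divisor classes, we
write $A\le B$ if $B-A$ is pseudoeffective. If $A\le B$ are nef classes in
dimension $d$, then $A^{d}\le B^{d}$.

Let $\Mb_{h,n}$ be the stack of stable $n$-pointed curves of genus $h$. It
carries the ample class $\kappa=\kappa_{1}$, the nef classes
$\psi_{1},\dots,\psi_{n}$ and the divisor $\delta_{0}$ of curves with a
nonseparating node. For the forgetful map $\pi:\Mb_{h,n+1}\to\Mb_{h,n}$, we have
\begin{equation}\label{forget}
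\kappa=\pi^{*}\kappa+\psi_{n+1},\qquad \pi_{*}(\psi_{n+1}^{2})=\kappa,\qquad
\delta_{0}=\pi^{*}\delta_{0}.
\end{equation}
The class $\psi_{n+1}$ has degree $2h-2+n$ on the fibers. For $i\le n$, the class
$\psi_{i}-\pi^{*}\psi_{i}$ is an effective boundary divisor on which
$\psi_{n+1}$ is trivial. Under a gluing map, $\kappa$ pulls back to the sum of
the classes $\kappa$ of the factors, and the conormal line of a node is the sum
of the two classes $\psi$ of its branches. See \cite{ACG}. On $\Mb_{g}$, we
regard $\kappa$ as the line bundle $12\lambda-\delta$, which is defined over
$\Z$. Here $\lambda$ is the Hodge line bundle and $\delta$ is the whole boundary.

For $s_{1},\dots,s_{n}\ge 0$, let
$$u_{h,n}(s)=\frac{1}{(3h-3+n)!}\int_{\Mb_{h,n}}
\Big(\kappa+\sum_{i}s_{i}\psi_{i}\Big)^{3h-3+n},\qquad u_{h,n}=u_{h,n}(0).$$
By \cite{M1}, $(2\pi^{2})^{3h-3+n}u_{h,n}(s)$ is the Weil-Petersson volume for the
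boundary lengths $2\pi\sqrt{s_{i}}$. In this normalization, the estimates of
Mirzakhani (\cite{M2}, Section 3) and of Mirzakhani and Zograf \cite{MZ} read as
follows:

\begin{thm}
Let $A=2/\pi^{2}$. For $2h-2+n>0$ and $g\ge 2$,
\begin{gather}
u_{h,n}(s)\le u_{h,n}\exp\Big(\pi\sum_{i}\sqrt{s_{i}}\Big),\label{lengths}\\
u_{h,n+1}\le C(2h-2+n)\,u_{h,n},\label{add-point}\\
C^{-1}\le \frac{\sqrt{g}\;u_{g,0}}{A^{g}(2g-3)!}\le C.\label{closed}
\end{gather}
\end{thm}

From (\ref{add-point}) and (\ref{closed}), we obtain
\begin{equation}\label{upper}
u_{h,n}\le \frac{C^{n+1}A^{h}(2h-3+n)!}{\sqrt{h+1}}.
\end{equation}

\begin{lemma}\label{RR}
Let $Q$ be a smooth proper connected Deligne-Mumford stack of dimension $d$ with
projective coarse space and trivial generic stabilizer. Let $L_{1},\dots,L_{p}$
be nef line bundles on $Q$. Then, as $a\in\N^{p}$ tends to infinity,
$$h^{0}\Big(Q,\sum a_{i}L_{i}\Big)\le
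\frac{1}{d!}\Big(\sum a_{i}L_{i}\Big)^{d}+o(|a|^{d}).$$
\end{lemma}
\pf
A fixed multiple of each $L_{i}$ descends to the coarse space. So the direct
image of $\sum a_{i}L_{i}$ is a nef line bundle, whose class differs from
$\sum a_{i}L_{i}$ by a bounded amount, tensored with one of finitely many
torsion-free sheaves of rank one. Embed these sheaves in a sufficiently ample
line bundle. The lemma now follows from Fujita's vanishing theorem and the
Riemann-Roch theorem (see \cite{La}).
\epf

In the rest of the paper, $g$ is sufficiently large and
$$T=\lfloor c_{0}(\log g)^{2}\rfloor,$$
where $c_{0}>0$ is a sufficiently small absolute constant.

\section{Sections vanishing along the boundary}

In this section, we produce a section of a multiple of $\kappa$ with a zero of
high order along $\delta_{0}$. Let $\tau_{g}>0$ be the supremum of the numbers $t$
for which $\kappa-t\delta_{0}$ is pseudoeffective on $\Mb_{g}$.

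\begin{lemma}\label{push}
Let $t>0$ and $0\le s_{i}\le t$. If $\kappa+\sum s_{i}\psi_{i}-t\delta_{0}$ is
pseudoeffective on $\Mb_{g,n}$, then
\begin{equation}\label{push-1}
1+\frac{1}{\tau_{g}}\le\Big(1+\frac{1}{t}\Big)\Big(1+\frac{1}{2g-2}\Big)^{n}.
\end{equation}
Moreover,
\begin{equation}\label{push-2}
1+\frac{1}{\tau_{g}}\le\Big(1+\frac{1}{\tau_{g+1}}\Big)
\Big(1+\frac{1}{2g-2}\Big)^{2}.
\end{equation}
\end{lemma}
\pf
Suppose that $a\kappa+\sum_{i\le n}s_{i}\psi_{i}-t\delta_{0}$ is pseudoeffective,
where $a>0$. Intersect it with the nef class $\psi_{n}$, push it forward to
$\Mb_{g,n-1}$ and divide by $2g-3+n$. By (\ref{forget}), the resulting
pseudoeffective class is $a'\kappa+\sum_{i<n}s_{i}\psi_{i}-t\delta_{0}$, where
$$a'=a+\frac{a+s_{n}}{2g-3+n},\qquad
a'+t\le (a+t)\Big(1+\frac{1}{2g-2}\Big).$$
Starting from $a=1$ and repeating this $n$ times, we obtain (\ref{push-1}).

For $0<t<\tau_{g+1}$, the class $\kappa-t\delta_{0}$ is big on $\Mb_{g+1}$. So some
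section of some $m\kappa$ has order $t'm\ge tm$ along $\delta_{0}$. Its leading
coefficient is a nonzero section of $m(\kappa+t'\psi_{1}+t'\psi_{2})$ on
$\Mb_{g,2}$. This coefficient vanishes to order at least $t'm$ along
$\delta_{0}$, since a local equation of $\delta_{0}$ is the product of the
smoothing parameters of all nonseparating nodes. Apply (\ref{push-1}) with $t'$
and let $t$ tend to $\tau_{g+1}$.
\epf

\begin{prop}\label{boundary}
For some $m>0$, there is a nonzero section of $m\kappa$ on $\Mb_{g}$ vanishing to
order at least $Tm$ along $\delta_{0}$.
\end{prop}
\pf
Let $t=2T$, $J=\lceil\sqrt{g}\,\rceil$ and $G=g+J$. We claim that for some $j<J$ and
some $s_{i}\in[0,t]$, the class $\kappa+\sum s_{i}\psi_{i}-t\delta_{0}$ is
pseudoeffective on $\Mb_{G-j,2j}$.

Assume not. Then a nonzero section of $m\kappa$ on $\Mb_{G}$ has order $a_{1}<tm$
along $\delta_{0}$. Its leading coefficient is a nonzero section of
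$m\kappa+a_{1}(\psi_{1}+\psi_{2})$ on $\Mb_{G-1,2}$, which has order $a_{2}<tm$ along
$\delta_{0}$, and so on. Let $q_{1},\dots,q_{J}$ be the smoothing parameters along
the gluing map $\Mb_{g,2J}\to\Mb_{G}$. We have shown that no nonzero section lies
in the ideal $(q_{1}^{tm},\dots,q_{J}^{tm})$.

Filter the quotient by this ideal by the total degree in the $q_{i}$. The leading
term of a section belongs to
$$\bigoplus_{0\le a_{i}<tm}H^{0}\Big(\Mb_{g,2J},\;
m\kappa+\sum_{i=1}^{J}a_{i}(\psi_{2i-1}+\psi_{2i})\Big).$$
It is invariant under the permutations of the $J$ nodes, so it is determined by
its components with $a_{1}\le\cdots\le a_{J}$. Let $m$ tend to infinity through
sufficiently divisible integers. By Lemma \ref{RR}, (\ref{lengths}),
(\ref{closed}) and (\ref{upper}),
$$u_{G,0}\le\frac{t^{J}e^{2\pi J\sqrt{t}}}{J!}\,u_{g,2J}
\le\Big(\frac{Cte^{2\pi\sqrt{t}}}{J}\Big)^{J}u_{G,0}.$$
This is false when $c_{0}$ is small and $g$ is large. The claim is proved.

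Now we use (\ref{push-1}) in genus $G-j$, and then (\ref{push-2}) $J-j$ times. We
obtain
$$1+\frac{1}{\t au_{g}}\le\Big(1+\frac{1}{2T}\Big)\Big(1+\frac{1}{2g-2}\Big)^{2J}
\le 1+\frac{1}{2T}+\frac{C}{\sqrt{g}}.$$
Thus $\tau_{g}>T$, and $\kappa-T\delta_{0}$ is big.
\epf

\section{Sections vanishing on the twisted sectors}

In this section, we first define the order of a section on a twisted sector. We
then estimate the number of linear conditions imposed by one sector, and finally
sum over all sectors.

For $e\ge 2$, let $\mathcal{I}_{e}$ be the stack over $\Z[1/e]$ of stable curves of
genus $g$ with a faithful action of $\mu_{e}$ (see \cite{AGV}). It is empty for
large $e$. It is finite over $\Mb_{g}$ and, being locally the fixed locus of a
tame action, smooth over $\Z[1/e]$.

\begin{defn}
{\rm A {\it twisted sector} is a connected component $Z$ of
$\mathcal{I}_{e}\otimes\C$ for some $e\ge 2$. Its points are pairs $(X,\sigma)$,
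where $\sigma$ is the action of $\exp(2\pi i/e)$. If $\zeta\in\mu_{e}$ acts on a
vector by $\zeta^{a}$ with $0\le a<e$, we say that the vector has {\it weight}
$a/e$. We denote by $\mathcal{N}^{*}$ the part of nonzero weight of the cotangent
bundle of $\Mb_{g}$ pulled back to $Z$, and by $r=r(Z)$ its rank. We also let
$$\nu=\nu(Z)=g-\dim H^{0}(X,\omega_{X})^{\sigma}.$$}
\end{defn}

Choose formal coordinates on the deformation space of $X$ consisting of
eigenfunctions, and let $x_{1},\dots,x_{r}$ be those of nonzero weights
$w_{1},\dots,w_{r}$. The weight of $\prod x_{i}^{a_{i}}$ is defined to be the
rational number $\sum a_{i}w_{i}$. Let $F^{w}$ be the ideal generated by the
monomials of weight at least $w$. Every monomial in an eigenfunction of weight
$w_{i}$ has weight in $w_{i}+\N$. So $F^{w}$ does not depend on the coordinates,
and neither does the refinement of this filtration by the degree in the $x_{i}$.
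The subquotients of the refined filtration are the homogeneous components of
$\Sym\mathcal{N}^{*}$. All of this makes sense over $\Z[1/e]$.

We say that a section of $m\kappa$ {\it vanishes sufficiently on $Z$} if it lies
in $F^{Tm(r+\nu)}$ along $Z$. For large and sufficiently divisible $m$, this
imposes at most $(P(Z)+o(1))m^{3g-3}$ linear conditions, where
\begin{equation}\label{P}
P(Z)=\limsup_{m\to\infty}\frac{1}{m^{3g-3}}\sum_{w\le Tm(r+\nu)}
h^{0}\big(Z,(\Sym\mathcal{N}^{*})_{w}(m\kappa)\big).
\end{equation}

We need some combinatorial data of a general point $(X,\sigma)$ of $Z$. A
{\it vertex} $v$ is an orbit of $\sigma$ on the components of the normalization
of $X$. Let $o_{v}$ be its size, $X_{v}$ one of its members, $e_{v}$ the order of
$\sigma^{o_{v}}$ on $X_{v}$, and $d_{v}=o_{v}e_{v}$. We call $v$ {\it fixed} if
$d_{v}=1$ and {\it moving} otherwise. Let $h_{v}$ be the genus of
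$Y_{v}=X_{v}/\langle\sigma^{o_{v}}\rangle$. On $Y_{v}$, we mark the $n_{v}$ points
coming from branches of nodes of $X$ and the $m_{v}$ remaining branch points of
$X_{v}\to Y_{v}$. Let
$$\chi_{v}=2h_{v}-2+n_{v}+m_{v}.$$
Let $k_{v}$ be the total degree of $\omega_{X}$ on the components in $v$, and let
$k$ be the sum of the $k_{v}$ over the moving vertices. Then $1\le k\le 2g-2$.
Finally, let $V$ be the number of vertices, $q$ the number of fixed vertices and
$j$ the sum of the $n_{v}$ over the fixed vertices.

\begin{lemma}\label{numerics}
The pointed curves $Y_{v}$ are stable, and we have:
\begin{enumerate}
\item $X$ has at most $3k$ nodes, $q\le j\le 3k$ and $V\le 4k$.
\item $d_{v}(2h_{v}+n_{v}+m_{v})\le Ck_{v}$ for every $v$. In particular,
$\sum_{v}d_{v}n_{v}\le Ck$.
\item $2h_{v}-1+\frac{1}{2}n_{v}\le\frac{3}{4}k_{v}$ for every moving $v$.
\end{enumerate}
\end{lemma}
\pf
A node whose two branches lie on fixed vertices has an invariant smoothing
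parameter, so it does not occur at a general point of $Z$. A component on which
$\omega_{X}$ has degree $a$ carries at most $a+2\le 3a$ branches of nodes. This
proves Part 1.

Let $l_{1},\dots,l_{m_{v}}\ge 2$ be the ramification indices at the $m_{v}$ extra
branch points. By the Riemann-Hurwitz formula,
\begin{equation}\label{RH}
\frac{k_{v}}{d_{v}}=2h_{v}-2+n_{v}+\sum_{i}\Big(1-\frac{1}{l_{i}}\Big).
\end{equation}
This number is positive, so $\chi_{v}>0$. It is at least $\frac{1}{42}$ by
Hurwitz's bound, and $2h_{v}+n_{v}+m_{v}\le 2k_{v}/d_{v}+4$. Part 2 follows.

Let $v$ be moving and $y=2h_{v}-2+n_{v}$. Then $k_{v}\ge 2y$ by (\ref{RH}). The
left-hand side in Part 3 is $y+1-\frac{1}{2}n_{v}$. If $y\ge 1$, then $n_{v}\ge 1$ or
$y\ge 2$, and this number is at most $\frac{3}{2}y$. If $y\le 0$, it is not
positive unless $(h_{v},n_{v})=(1,0)$. In this last case it is $1$, while
$k_{v}=2g-2$.
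\epf

Over the open dense part of $Z$ where the topological type is constant, we
consider the covering obtained by ordering the vertices and, at each vertex, the
marked points of each of the two kinds. Its degree is $V!\prod n_{v}!\,m_{v}!$. Let
$Z'$ be a component of this covering. Deformations of the pointed curves $Y_{v}$
lift uniquely to deformations of $(X,\sigma)$ preserving the nodes. So $Z'$ is
\'etale over
$$\Mb=\prod_{v}\Mb_{h_{v},n_{v}+m_{v}}.$$
All degrees below are generic degrees of morphisms of stacks.

\begin{prop}\label{one-sector}
We have
$$P(Z)\deg(Z'/Z)\le e^{C\sqrt{T}k}\deg(Z'/\Mb)\prod_{v}u_{h_{v},n_{v}+m_{v}}.$$
\end{prop}
\pf
We divide the proof into four steps.

{\it Step 1: Passing to a covering.} Take a smooth projective variety $B$, an
open dense subset of which is generically finite over $Z'$, with the following
properties. It maps to $Z$ and to $\Mb$. The coverings $X_{v}\to Y_{v}$ extend to
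admissible coverings over $B$, and the preimages of the marked points are
sections. The map $B\to\Mb_{g}$ factors through the gluing map attached to the
dual graph of the general $X$. Such a $B$ exists by the properness of these
stacks and of the stack of admissible coverings (see \cite{ACG}).

The number $(3g-3)!P(Z)$ is the volume of a line bundle on a weighted projective
bundle over $Z$ compactifying the total space of $\mathcal{N}$. This total space
has trivial generic stabilizer. Indeed, an element of the stabilizer acts
trivially on both $\mathcal{N}$ and the tangent space of $Z$, hence on the
deformation space of $X$, and $g\ge 3$. Under a generically finite morphism,
volumes are multiplied by the degree (\cite{Ho}, Lemma 4.3). So replacing $Z$ by
$B$ on the right-hand side of (\ref{P}) gives $P(Z)\deg(B/Z)$.

With all preimages of marked points marked, the logarithmic dualizing sheaf
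$\omega_{\log}$ of $X_{v}$ is the pull-back of that of $Y_{v}$. Hence the class
$\kappa$ of $X_{v}$ is $e_{v}\kappa_{v}$, where $\kappa_{v}$ is that of $Y_{v}$. Also,
each class $\psi$ of $X_{v}$ is the corresponding class of $Y_{v}$ divided by the
ramification index. Forgetting marked points can only decrease these classes.
In particular,
\begin{equation}\label{kappa-B}
\kappa\le\sum_{v}d_{v}\kappa_{v}\quad\mbox{on }B.
\end{equation}

{\it Step 2: Embedding $\mathcal{N}^{*}$ in a sum of nef line bundles.} On $B$, the
cotangent bundle of $\Mb_{g}$ is an equivariant extension of the sum of the
cotangent bundles of the moduli of the pointed components by the sum of the
conormal lines of the nodes. For an upper bound in (\ref{P}), we may replace
this extension by the direct sum.

Consider an orbit of $o$ nodes with branches on the vertices $v$ and $v'$, which
may coincide. Then $o\le\min(d_{v},d_{v'})$. The sum of the $o$ conormal lines
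splits into $o$ eigenlines. Each is nef and is bounded by the sum of a class
$\psi$ of $Y_{v}$ and a class $\psi$ of $Y_{v'}$. Their weights are
$(\theta+i)/o$ for $0\le i<o$, where $0\le\theta<1$. Since $\sigma^{d_{v}d_{v'}}$ is
the identity on both vertices, a nonzero weight is at least $1/(d_{v}d_{v'})$.
Thus, with $w$ running over the nonzero weights,
\begin{equation}\label{node-weights}
\prod\frac{1}{w}\le d_{v}d_{v'}\frac{o^{o}}{o!}\le C^{d_{v}+d_{v'}},\qquad
\sum\frac{1}{w}\Big(\frac{1}{d_{v}}+\frac{1}{d_{v'}}\Big)\le 2(d_{v}+d_{v'}).
\end{equation}

Fixed vertices contribute only the weight $0$. Let $v$ be moving. Its weights
lie in $d_{v}^{-1}\Z$. By restriction to $X_{v}$, its part of a given weight embeds
in an eigenbundle of the direct image of $\omega_{\log}^{\otimes 2}$ on $X_{v}$. An
eigensection vanishing at $2\chi_{v}+1$ general points vanishes on their orbits,
and so it is zero. Hence each weight has multiplicity at most $2\chi_{v}+1$. Let
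$r_{v}$ be the number of nonzero weights at $v$, counted with multiplicity. By
Lemma \ref{numerics},
\begin{equation}\label{vertex-weights}
\prod\frac{1}{w}\le\Big(\frac{d_{v}^{d_{v}}}{d_{v}!}\Big)^{2\chi_{v}+1}\le C^{k_{v}},
\qquad \sum\frac{1}{wd_{v}}\le r_{v}\le Ck_{v}.
\end{equation}

Put $r_{v}=0$ for fixed $v$. Let $Q$ be a smooth projective model of the fiber
product $\prod_{v}X_{v}^{r_{v}}$ over $B$ which maps both to this fiber product and
to
$$\Mb'=\prod_{v}\Mb_{h_{v},n_{v}+m_{v}+r_{v}}.$$
Then $\deg(Q/\Mb')=\deg(B/\Mb)\prod e_{v}^{r_{v}}$. On a curve, a space of sections
of dimension $p$ is separated by evaluation at $p$ general points. So on $Q$,
evaluation at the new points embeds each eigenbundle of $v$ in a sum of nef line
bundles. Each of these is bounded by twice the class $\psi$ of a new point on
$\Mb'$.

Altogether, we have replaced $\mathcal{N}^{*}$ by a subsheaf of a sum of nef line
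bundles $L_{1},\dots,L_{r}$ on $Q$ with weights $w_{1},\dots,w_{r}$. By
(\ref{node-weights}), (\ref{vertex-weights}) and Lemma \ref{numerics},
\begin{equation}\label{all-weights}
r\le Ck,\qquad \prod_{i=1}^{r}\frac{1}{w_{i}}\le C^{k}.
\end{equation}
We also have $\nu\le 2k$. Indeed, an eigensection of $\omega_{X}$ of nonzero weight
vanishes on the fixed vertices, and a line bundle of degree $a\ge 1$ on a
component has at most $2a$ independent sections.

{\it Step 3: Comparison with volumes.} Let $\kappa'_{v}$ be the class $\kappa$ of the
$v$-th factor of $\Mb'$, and let $D=\sum d_{v}(\kappa'_{v}-\kappa_{v})$. By
(\ref{forget}), $\kappa'_{v}-\kappa_{v}$ is a sum of $r_{v}$ nef classes, one for each
new point. The product of these classes has degree
$\prod_{i=0}^{r_{v}-1}(\chi_{v}+i)$ on the fibers of the map forgetting the new
points. Let $r'=\sum r_{v}$. Then on a general fiber of $Q\to B$,
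\begin{equation}\label{fiber}
\frac{D^{r'}}{r'!}\ge\Phi,\qquad\mbox{where}\quad
\Phi=\prod_{v}(e_{v}d_{v})^{r_{v}}\prod_{i=0}^{r_{v}-1}(\chi_{v}+i).
\end{equation}

Let $H$ be ample on $Q$ and let $\epsilon>0$ be rational. By Serre's vanishing
theorem and (\ref{fiber}), $m(D+\epsilon H)$ has at least $(\Phi-o(1))m^{r'}$
sections which are linearly independent over the function field of $B$.
Multiplying by these sections, we obtain
$$(\Phi-o(1))m^{r'}h^{0}\big(B,(\Sym\mathcal{N}^{*})_{w}(m\kappa)\big)\le
\sum_{\sum a_{i}w_{i}=w}h^{0}\Big(Q,\;m(\kappa+D+\epsilon H)+\sum a_{i}L_{i}\Big).$$
We sum over $w$, apply Lemma \ref{RR}, and let first $m\to\infty$ and then
$\epsilon\to 0$. The result is
\begin{equation}\label{integral}
\Phi\,P(Z)\deg(B/Z)\le\int_{\Delta}
\frac{(\kappa+D+\sum s_{i}L_{i})^{\dim Q}}{(\dim Q)!}\,ds,
\end{equation}
where $\Delta$ is the simplex given by $s_{i}\ge 0$ and $\sum w_{i}s_{i}\le T(r+\nu)$.

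{\it Step 4: Estimating the integral.} By (\ref{kappa-B}) and Step 2,
$$\kappa+D+\sum_{i}s_{i}L_{i}\le\sum_{v}d_{v}\Big(\kappa'_{v}+\sum_{p}t_{v,p}\psi_{p}\Big).$$
Here $p$ runs over the marked points of the $v$-th factor of $\Mb'$. Each
$t_{v,p}$ is a sum of terms $s_{i}/d_{v}$, and every index $i$ occurs twice in
total. By the Cauchy-Schwarz inequality and the second inequalities in
(\ref{node-weights}) and (\ref{vertex-weights}),
$$\sum_{v,p}\sqrt{t_{v,p}}\le\Big(Ck\sum_{i}w_{i}s_{i}\Big)^{1/2}\le C\sqrt{T}k.$$
We now use (\ref{lengths}), and then (\ref{add-point}) to remove the new points.
We find that the integrand in (\ref{integral}) is at most
$$\Phi\deg(B/\Mb)\,e^{C\sqrt{T}k}\prod_{v}d_{v}^{3h_{v}-3+n_{v}+m_{v}}\,
u_{h_{v},n_{v}+m_{v}}.$$
The product of the powers of the $d_{v}$ is at most $C^{k}$ by Lemma
\ref{numerics}. By (\ref{all-weights}), the volume of $\Delta$ is
$$\frac{T^{r}(r+\nu)^{r}}{r!\prod w_{i}}\le T^{r}e^{r+\nu}C^{k}\le e^{C\sqrt{T}k}.$$
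Dividing (\ref{integral}) by $\Phi\deg(B/Z')$ proves the proposition.
\epf

To sum over the sectors, we need the following elementary inequality:

\begin{lemma}\label{factorials}
Let $b_{1},\dots,b_{q}\in\N$ have sum $b$. Then
$$\sum\prod_{i=1}^{q}\frac{a_{i}!}{b_{i}!}\le 3^{q}\,\frac{a!}{b!},$$
where the sum is over the integers $a_{i}\ge b_{i}$ with sum $a$.
\end{lemma}
\pf
Let $c_{i}=a_{i}-b_{i}$ and $c=a-b$. Since $\prod\binom{a_{i}}{b_{i}}\le\binom{a}{b}$,
each term is at most $\frac{a!}{b!}\cdot\frac{\prod c_{i}!}{c!}$. The sum of the
last factors is at most $3^{q}$, by induction on $q$ and the inequality
$\sum_{i=0}^{c}\binom{c}{i}^{-1}\le 3$.
\epf

\begin{thm}\label{sectors}
For some $m>0$, there is a nonzero section of $m\kappa$ on $\Mb_{g}$ which vanishes
sufficiently on every twisted sector.
\end{thm}
\pf
For sufficiently divisible $m$, we have $h^{0}(m\kappa)\sim u_{g,0}m^{3g-3}$. So it
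is enough to prove $\sum_{Z}P(Z)<u_{g,0}$.

We call the sequence of the tuples $(h_{v},n_{v},m_{v},o_{v},e_{v})$ the {\it type} of
$Z'$. The sum of $\deg(Z'/\Mb)$ over all $Z'$ of a given type is at most the number
of ways of reconstructing $(X,\sigma)$ from given pointed curves $Y_{v}$. There are
at most $\prod e_{v}^{2h_{v}+n_{v}+m_{v}}\le C^{k}$ choices of the cyclic coverings
with their generators. These determine the normalization of $X$ with the action
of $\sigma$. Next we choose an involution on the $n=\sum n_{v}\le 6k$ orbits of
branches of nodes, in at most $2^{n}n^{n/2}\le C^{k}k^{n/2}$ ways. (An orbit may be
glued to itself.) Finally, the equivariant identifications of the paired orbits
can be chosen in at most $\prod d_{v}^{n_{v}}\le C^{k}$ ways. Summing Proposition
\ref{one-sector} over all $Z'$, we therefore obtain
\begin{equation}\label{sum-1}
\sum_{Z}P(Z)\le\sum_{\rm types}e^{C\sqrt{T}k}\,\frac{k^{n/2}}{V!}
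\prod_{v}\frac{u_{h_{v},n_{v}+m_{v}}}{n_{v}!\,m_{v}!}.
\end{equation}

Fix $k$. By Lemma \ref{numerics}, there are at most $C^{k}$ choices for all the
entries of the type other than the genera of the fixed vertices. Fix these
entries too. By (\ref{upper}), the factor of a moving vertex in (\ref{sum-1}) is
at most
$$C^{k_{v}}\frac{(2h_{v}+n_{v}+m_{v})!}{n_{v}!\,m_{v}!}\le C^{k_{v}}k^{2h_{v}}.$$
For a fixed vertex, $m_{v}=0$. Put $a_{v}=2h_{v}-3+n_{v}$ and
$b_{v}=\max(0,n_{v}-3)$. The sum of the $a_{v}$ is $2g-2-k-q$, and the sum of the
genera of the fixed vertices differs from $g$ by at most $Ck$. By (\ref{upper})
and Lemma \ref{factorials}, the product of the factors of the fixed vertices,
summed over their genera, is at most
$$C^{k}A^{g}\,\frac{(2g-2-k-q)!}{b!},\qquad\mbox{where}\quad
b=\sum b_{v}\ge\max(0,j-3q)\ge\frac{j-3q}{2}.$$

We have $1/V!\le e^{k}k^{-V}$ and $1/b!\le e^{k}k^{-b}$. By Part 3 of Lemma
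\ref{numerics}, the total exponent of $k$ is thus
$$\frac{j}{2}-q-b+\sum_{v\;{\rm moving}}\Big(2h_{v}-1+\frac{n_{v}}{2}\Big)
\le\frac{q}{2}+\frac{3k}{4}.$$
Moreover, $(2g-2-k-q)!\le(C/g)^{k+q-1}(2g-3)!$ and $k^{q/2}g^{1-q}\le C^{k}$. (For
the last inequality when $q=0$, note that then $k=2g-2$.) Using (\ref{closed}),
we arrive at
\begin{equation}\label{sum-2}
\frac{1}{u_{g,0}}\sum_{Z}P(Z)\le\sqrt{g}\,\sum_{k=1}^{2g-2}
\left(\frac{e^{C\sqrt{T}}k^{3/4}}{g}\right)^{k}.
\end{equation}
For small $c_{0}$, we have $e^{C\sqrt{T}}\le g^{1/20}$. The terms $k=1,2$ then
contribute $O(g^{-9/20})$ to (\ref{sum-2}). The other terms contribute at most
$\sqrt{g}\sum_{k\ge 3}(2g^{-1/5})^{k}=O(g^{-1/10})$. The theorem follows.
\epf

\section{Conductors, heights and rational points}

We now use the sections constructed above to prove our main results.

The conditions in Proposition \ref{boundary} and Theorem \ref{sectors} are
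linear conditions defined over $\Q$, and they are preserved by taking powers. So,
after clearing denominators, we can choose nonzero sections $s_{1}$ and $s_{2}$ of
one line bundle $m\kappa$ on $\Mb_{g}$ over $\Z$ satisfying the first and the second
set of conditions, respectively. The divisor $\delta_{0}$ is flat over $\Z$, and
the subquotients of the filtration $F^{w}$ are flat over $\Z[1/e]$. Hence the
conditions also hold over these rings. Let $s=s_{1}s_{2}$, and let $W\subset M_{g}$
be its zero locus. This is a proper closed subset defined over $\Q$.

Let $X$ be a smooth curve of genus $g$ over a number field $K$, with moduli point
outside $W$. For a prime $\mathfrak{p}$ of $K$, pull back $s$ and a local equation of
$\delta_{0}$ by a stable model of $X$ over a finite extension of $K_{\mathfrak{p}}$. We
denote their valuations by $\ord_{\mathfrak{p}}s$ and $\ord_{\mathfrak{p}}\delta_{0}$,
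where a uniformizer of $K_{\mathfrak{p}}$ has valuation $1$. These are nonnegative
rational numbers. Let $f_{\mathfrak{p}}$ be the conductor exponent of the Jacobian.

\begin{prop}\label{local}
If the residue characteristic of $\mathfrak{p}$ is larger than $2g+1$, then
$$\ord_{\mathfrak{p}}s\ge\frac{Tm}{2}f_{\mathfrak{p}}.$$
\end{prop}
\pf
Let $\mathcal{O}$ be the ring of integers of the completed maximal unramified
extension of $K_{\mathfrak{p}}$, with uniformizer $\varpi$. By \cite{ST} and
\cite{DM}, $X$ has a stable model over a tame extension
$\mathcal{O}'=\mathcal{O}[z]$, $z^{e}=\varpi$. The Galois group $\mu_{e}$ acts on the
special fiber $X_{0}$ and on its universal deformation ring $R$. The classifying
map $R\to\mathcal{O}'$ is local and equivariant. Hence an eigenfunction of weight
$w$ is sent to an element of valuation at least $w$.

Let $r$ and $\nu$ be defined for this action as in Section 4. If the action is
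nontrivial, it gives a point of some $\mathcal{I}_{e'}$, and $r$ and $\nu$ are
locally constant on $\mathcal{I}_{e'}$. If it is trivial, $r=\nu=0$. In both cases,
\begin{equation}\label{local-1}
\ord_{\mathfrak{p}}s\ge Tm(\ord_{\mathfrak{p}}\delta_{0}+r+\nu).
\end{equation}

Let $\ell$ be a prime invertible in $\mathcal{O}$. The inertia invariants in the
first $\ell$-adic cohomology of $X$ are $H^{1}(X_{0},\Q_{\ell})^{\mu_{e}}$ (see
\cite{G}). Let $a$ be the sum of the genera of the components of the quotient of
the normalization of $X_{0}$. Let $b$ be the rank of the invariant part of the
first homology of the dual graph. Then
$$\dim H^{1}(X_{0},\Q_{\ell})^{\mu_{e}}=2a+b,\qquad
g-\nu=\dim H^{0}(X_{0},\omega)^{\mu_{e}}=a+b.$$
Since the ramification is tame, $f_{\mathfrak{p}}=2g-2a-b=2\nu+b$.

The number $b$ is at most the number of orbits of nonseparating nodes. The
smoothing parameters of the nodes are linearly independent in the cotangent
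space. So each orbit contributes at least $1$ to $r$, unless it consists of one
node with an invariant smoothing parameter. In the latter case, the image of this
parameter lies in $\varpi\mathcal{O}$, and the node contributes at least $1$ to
$\ord_{\mathfrak{p}}\delta_{0}$. Thus
$$f_{\mathfrak{p}}\le 2\nu+r+\ord_{\mathfrak{p}}\delta_{0}.$$
Together with (\ref{local-1}), this gives the proposition.
\epf

\begin{thm}\label{main}
There is an absolute constant $C_{0}$ with the following property. For every
sufficiently large $g$, there are a proper closed subset $W$ of $M_{g}$ and a
constant $c(g)$ such that
$$\frac{\log N(X/K)}{[K:\Q]}\le\frac{C_{0}}{(\log g)^{2}}\,h(X)+c(g)$$
for every number field $K$ and every curve $X$ of genus $g$ over $K$ whose moduli
point is not in $W$.
\end{thm}
\pf
Since $\kappa=12\lambda-\delta$, we can view $s$ as a section of $24m\lambda$ which
vanishes on the whole boundary. Its valuation at $\mathfrak{p}$ is then at least
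$\ord_{\mathfrak{p}}s$. The Hodge metric has logarithmic singularities along the
boundary \cite{F1}, so the Hodge norm of $s$ is bounded on $M_{g}(\C)$. Computing
the stable Faltings height with this section, we obtain
$$24m\,h(X)\ge\frac{1}{[K:\Q]}\sum_{\mathfrak{p}}\ord_{\mathfrak{p}}s\cdot\log N\mathfrak{p}
-c_{1}(g).$$
By \cite{BK}, if $\mathfrak{p}$ lies over a prime $p\le 2g+1$, then $f_{\mathfrak{p}}$ is
at most a constant depending on $g$ times the ramification index of $\mathfrak{p}$
over $p$. So these primes contribute at most $c_{2}(g)[K:\Q]$ to $\log N(X/K)$.
Applying Proposition \ref{local} at all the other primes, we have
$$\frac{\log N(X/K)}{[K:\Q]}\le\frac{48}{T}\,h(X)+c_{3}(g).$$
Since $T=\lfloor c_{0}(\log g)^{2}\rfloor$ and $h(X)$ is bounded below in terms of
$g$, the theorem follows.
\epf

\begin{cor}\label{lang}
Let $g$ be sufficiently large, and let $W'$ be the union of $W$ and the locus of
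curves with a nontrivial automorphism. Let $K$ be a number field. If
(\ref{szpiro}) holds for the curves of genus $g$ over $K$ with some
$\gamma<(\log g)^{2}/C_{0}$, then $M_{g}(K)\setminus W'$ is finite.

In particular, if (\ref{szpiro}) holds with $\gamma$ independent of $g$ and $K$,
then the strong form of Lang's conjecture holds for $M_{g}$ for all sufficiently
large $g$.
\end{cor}
\pf
A curve without nontrivial automorphisms is defined over its field of moduli.
So every point of $M_{g}(K)\setminus W'$ comes from a curve $X$ over $K$. Theorem
\ref{main} and (\ref{szpiro}) bound $h(X)$ in terms of $g$, $K$ and $\gamma$. By
\cite{F1} and the Torelli theorem, only finitely many points of $M_{g}(K)$ have
bounded stable Faltings height.
\epf

\begin{rema}
{\rm The same proof gives the following unconditional statement for large $g$. If
$M_{g}(K)$ is Zariski dense, then there are curves $X_{i}$ of genus $g$ over $K$
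such that $h(X_{i})\to\infty$ and
$$\liminf_{i\to\infty}\frac{[K:\Q]\,h(X_{i})}{\log N(X_{i}/K)}
\ge\frac{(\log g)^{2}}{C_{0}}.$$}
\end{rema}

\end{document}
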